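\documentclass[twoside,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Le}[theorem]{Lemma}
\newtheorem{Prop}[theorem]{Proposition}
\newtheorem{Cor}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\h}{\mathbb H}
\newcommand{\n}{\mathfrak n}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\def\la{\lambda}
\def\ga{\gamma}
\def\La{\Lambda}

\begin{document}

\title{Optimal embeddings of negatively curved $N\rtimes\R$\\ in real hyperbolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every homogeneous manifold of negative curvature we find the least dimension of a real hyperbolic space in which it embeds quasiisometrically. We obtain it by finding the optimal target dimension in Assouad's embedding theorem for all homogeneous nilpotent groups. The same method applies to all groups of polynomial growth. For example, the snowflakes of the Heisenberg group with exponent in $(4/5,1)$ embed in $\R^5$, and the complex hyperbolic plane embeds in $\h^6$ but not in $\h^5$.
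\end{abstract}

{\small {\bf Mathematics Subject Classification (2020).} 20F65, 30L05, 30L10, 53C23.}

\tableofcontents

\section{Introduction}\label{s0}

This paper is about quasiisometric embeddings of negatively curved solvable Lie groups in real hyperbolic spaces, and about biLipschitz embeddings of their ideal boundaries in Euclidean spaces.

Let $N$ be a simply connected nilpotent Lie group of dimension $n\ge1$. Let $D$ be a derivation of its Lie algebra whose eigenvalues have real parts $0<\la_1\le\dots\le\la_n$, and let $S=N\rtimes_D\R$. By Heintze's theorem \cite{H}, every homogeneous manifold of negative curvature is such a group with a left invariant metric. The ideal boundary of $S$ is $N\cup\{\infty\}$, and $N$ carries a parabolic visual quasimetric $d_D$; see Section \ref{groups}. We put
\[
Q=\tr D,\qquad q=Q/\la_1\ge n .
\]
The number $Q$ is the Hausdorff dimension of $(N,d_D)$, and $q$ is the conformal dimension of the boundary \cite{P2}.

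Xie \cite{X} classified the groups $G_A=\R^n\rtimes_A\R$ up to quasiisometry, and so determined which of them are quasiisometric to $\h^{n+1}$. On the other hand, Bonk and Schramm \cite{BS} showed that every $S$ embeds quasiisometrically in some $\h^{m+1}$. Our two main results say exactly which $m$ occur.

\begin{theorem}\label{main1}
Suppose that $S=N\rtimes_D\R$ is not quasiisometric to $\h^{n+1}$. Then $S$ embeds quasiisometrically in $\h^{m+1}$ if and only if $m>q$.
\end{theorem}

\begin{theorem}\label{main2}
Suppose that $\la_1>1$. Then $(N,d_D)$ admits a biLipschitz embedding in $\R^m$ if and only if $m>Q$.
\end{theorem}

The condition $\la_1>1$ says that $d_D$ is a snowflake of a metric, up to a bounded factor. It cannot be relaxed to $\la_1\ge1$, since the Heisenberg group has no biLipschitz embedding in any Euclidean space. The embedding in Theorem \ref{main1} can be chosen to multiply all distances by one constant, up to a bounded additive error.

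We list some consequences. The first uses the real part Jordan form of a matrix, which is its Jordan form with the eigenvalues replaced by their real parts.

\begin{Cor}\label{c1}
The group $G_A$ embeds quasiisometrically in $\h^{m+1}$ if and only if either $m>\tr A/\la_1$, or $m=n$ and the real part Jordan form of $A$ is scalar.
\end{Cor}

\begin{Cor}\label{c2}
Let $k\ge2$. The smallest real hyperbolic spaces containing quasiisometric copies of the complex hyperbolic $k$-space, the quaternionic hyperbolic $k$-space and the Cayley plane are $\h^{2k+2}$, $\h^{4k+4}$ and $\h^{24}$ respectively.
\end{Cor}

The next two statements give the optimal dimension in Assouad's theorem.

\begin{Cor}\label{c3}
Let $(G,d)$ be a Carnot group of Hausdorff dimension $Q\ge1$, and let $0<\alpha<1$. Then $(G,d^\alpha)$ admits a biLipschitz embedding in $\R^m$ if and only if $m>Q/\alpha$.
\end{Cor}

\begin{Cor}\label{c4}
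Let $\Gamma$ be a finitely generated group of polynomial growth of degree $Q\ge1$, with a word metric $d$, and let $0<\alpha<1$. Then $(\Gamma,d^\alpha)$ admits a biLipschitz embedding in $\R^m$ if and only if $m>Q/\alpha$.
\end{Cor}

Assouad \cite{A} proved that the snowflakes of a doubling metric space embed in Euclidean spaces, and he found the optimal dimension for an interval. David and Toro \cite{DT} embedded the snowflakes of $\R^n$ in $\R^{n+1}$ for $\alpha$ close to $1$. Naor and Neiman \cite{NN} showed that for a general doubling space the dimension stays bounded as $\alpha\to1$. Tao \cite{T} obtained bounded dimension together with optimal distortion for the Heisenberg group, and Ryoo \cite{R} did so for Carnot groups; these two papers use iterations of Nash type. The dimensions in \cite{NN,T,R} are not optimal, and we know of no earlier determination of the optimal dimension for a nonabelian group. Unlike \cite{T,R}, we do not control the distortion as $\alpha\to1$.

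The necessity of our conditions is essentially Pansu's \cite{P2}. The new part is the construction. At each scale we embed $N$, with a left invariant Riemannian metric, together with a tubular neighborhood. To reach the next scale the metric must be stretched, and we do this by folding $N$ inside its tube. In codimension $c$, a stretch by a factor $F$ in one direction can be made at the cost of a factor about $F^{1/c}$ in the width of the tube. This is just what volume allows, and it leads to the condition $m>Q$. When $N$ is not abelian the directions to be stretched need not be integrable, so each fold has to be switched off on some set. We divide each stretch into many folds, in such a way that every point misses only boundedly many of them. What is missing is then supplied by a wasteful procedure whose total cost is negligible.

The folds are relatives of the corrugations of Nash \cite{N} and Kuiper \cite{K}, and of the thick embeddings studied by Gromov and Guth \cite{GG}. The device that controls the missed folds goes back to Ostrand \cite{O}. Absorbing constants by taking a large ratio between successive scales is a familiar idea; compare \cite{WY}. We treat only real hyperbolic targets, and we leave open the same question for other negatively curved homogeneous targets.

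\section{Some basic definitions}\label{prelimi}

A map $f$ between metric spaces is a \emph{quasiisometric embedding} if there are constants $L,C$ with
\[
L^{-1}d(x,y)-C\le d(f(x),f(y))\le L\,d(x,y)+C\qquad\text{for all }x,y .
\]
It is a \emph{biLipschitz embedding} if this holds with $C=0$. We use the latter term also for quasimetrics, which satisfy the triangle inequality only up to a constant factor. An injective map between quasimetric spaces is \emph{quasisymmetric} if there is a homeomorphism $\omega$ of $[0,\infty)$ such that $d(x,y)\le t\,d(x,z)$ implies $d(f(x),f(y))\le\omega(t)\,d(f(x),f(z))$.

A compact set $E\subset\R^m$ is \emph{porous} if for some $\epsilon>0$, every ball of radius $\rho\le1$ centered on $E$ contains a ball of radius $\epsilon\rho$ that misses $E$. A porous set has upper box dimension less than $m$ \cite{L}. That is, there are $s<m$ and $C$ such that the $\rho$-separated subsets of $E$ have at most $C\rho^{-s}$ points for $\rho\le1$.

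\section{Negatively curved $N\rtimes\R$}\label{groups}

In this section we recall the boundary quasimetric and prove the obstruction to embedding.

Let $\n$ be the Lie algebra of $N$ and let $\delta_t$ be the automorphism of $N$ with differential $e^{tD}$. Fix a left invariant Riemannian metric $\ga$ on $N$. We give $S=N\times\R$ the left invariant metric $\delta_{-t}^*\ga+dt^2$. For $x\ne y$ we define $d_D(x,y)=e^t$, where $t$ is the least number with $\dist_\ga(\delta_{-t}x,\delta_{-t}y)\le1$. This quasimetric is left invariant, and
\[
d_D(\delta_tx,\delta_ty)=e^t\,d_D(x,y),\qquad d_{D/\alpha}=d_D^{\,\alpha}.
\]
A change of $\ga$ changes $d_D$ by a bounded factor. A ball of radius $r$ has Haar measure proportional to $r^Q$.

We need two standard facts about Gromov hyperbolic spaces; see \cite{BS} and \cite[Sections 5 and 6]{SX}. First,
\begin{equation}\label{distance}
\dist_S\big((x,s),(y,t)\big)=2\max\{s,t,\log d_D(x,y)\}-s-t+O(1).
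\end{equation}
Second, a quasiisometric embedding $S\to\h^{m+1}$ induces an embedding of the boundary spheres. On a small ball of $(N,d_D)$ this is a quasisymmetric map into $\R^m$.

The following proposition is Pansu's estimate \cite{P2} combined with porosity. Its proof is a $Q$-variation argument of the kind used in \cite{X}.

\begin{Prop}\label{obstruction}
Let $f$ be a quasisymmetric embedding of an open ball of $(N,d_D)$ in $\R^m$. Then $q\le m$. If $m>n$, then the image of every relatively compact subball is porous after taking its closure, and $q<m$.
\end{Prop}

\begin{proof}
Let $B$ be a relatively compact subball and $E=f(\overline B)$. Suppose that $m>n$ and that $E$ is not porous. Then there are $x_i\in\overline B$ and $\rho_i\le 1$ such that $E$ is $(\rho_i/i)$-dense in the ball of radius $\rho_i$ about $f(x_i)$. Since $E$ has empty interior, $\rho_i\to0$. Consider the maps
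\[
x\longmapsto\rho_i^{-1}\big(f(x_i\delta_{t_i}x)-f(x_i)\big),
\]
with $t_i$ chosen so that the image of the unit ball has diameter comparable to $1$. They are uniformly quasisymmetric, so a subsequence converges to a proper embedding $N\to\R^m$. By quasisymmetry, the preimages of the unit ball of $\R^m$ stay in a bounded set. Hence the image of the limit contains that ball, which contradicts invariance of domain. So $E$ is porous.

Now let $s$ be the upper box dimension of $E$, and let $p>\max\{s,1\}$. It suffices to prove $q\le p$. For small $r$, let $\{x_a\}$ be a maximal $r$-separated subset of $B$. Let $o_a$ be the oscillation of $f$ on the ball of radius $Cr$ about $x_a$, where $C$ is a large fixed constant. Quasisymmetry gives $|f(x_a)-f(x_b)|\gtrsim o_a$ for $b\ne a$. Counting the indices with $o_a$ in each dyadic range, we see that $\sum o_a^p$ is bounded independently of $r$.

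Choose $X\ne0$ in the sum of the generalized eigenspaces of $D$ with real part $\la_1$, and let $\la>\la_1$. For small $r$ and $|\tau|\le r^\la$ we have $d_D(e,\exp\tau X)\le r$. Fix a smaller ball $B'$ and $\tau_0>0$ such that the paths $x\exp\tau X$, with $x\in B'$ and $0\le\tau\le\tau_0$, stay in $B$. Then $|f(x\exp\tau_0X)-f(x)|\gtrsim1$ on $B'$. Cut each path into about $r^{-\la}$ steps and integrate over $x\in B'$. Since Haar measure is right invariant, H\"older's inequality gives
\[
1\lesssim r^{Q-\la}\sum_ao_a\lesssim r^{Q-\la}\,r^{-Q(1-1/p)}=r^{Q/p-\la}.
\]
Letting $r\to0$ and then $\la\to\la_1$ gives $q\le p$.
\end{proof}

\section{Tubes and folds}\label{folds}

This section contains the two operations from which the embeddings are built. Throughout, $m>n$ and $c=m-n$, and $B(r)$ is the open ball of radius $r$ about $0$ in $\R^c$. The letters $C$ and $K$ denote constants that depend only on $m$ and may change from line to line.

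We identify each tangent space of $N$ with $\n$ by left translation. The symbol $\nabla$ denotes differentiation along left invariant vector fields and along $\R^c$. Riemannian metrics on $N$ are not assumed to be left invariant.

Let $\ell>0$. A metric $g$ is \emph{$\ell$-slow} if at every point
\[
|[X,Y]|_g\le\ell^{-1}|X|_g|Y|_g\quad(X,Y\in\n),\qquad|\nabla^jg|_g\le\ell^{-j}\quad(j=1,2).
\]
A nowhere vanishing function or $1$-form $\tau$ is \emph{$\ell$-slow} for $g$ if $|\nabla^j\tau|_g\le\ell^{-j}|\tau|_g$ for $j=1,2$.

Suppose that $g$ is $\ell$-slow and $\rho\le\ell/C$. By the Campbell--Hausdorff formula, the exponential coordinates $v=\log(x_0^{-1}x)$ are almost Euclidean on the ball of radius $\rho$ about $x_0$. More precisely, $g$ differs from $g_{x_0}$, and $dv$ differs from the identity, by a relative error at most $C\rho/\ell$, and $|\nabla^jdv|\le C\ell^{-j}$ for $j=1,2$. Hence the usual quantitative inverse function theorem applies: a map with singular values in $[1/C,C]$ and second derivatives at most $C/\rho$ is injective on balls of radius a fixed fraction of $\rho$.

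Let $U\subset N$ be open, let $g$ be an $r$-slow metric on $U$, and let $\La\ge1$. A \emph{$\La$-tube over $(g,r)$} is a smooth injective map $\Phi:U\times B(r)\to\R^m$ such that, for the product of $g$ and the Euclidean metric,
\[
\La^{-1}|w|\le|D\Phi(w)|\le\La|w|\quad\text{for all }w,\qquad|\nabla^2\Phi|\le\La/r .
\]
We call $r$ its \emph{width} and $u=\Phi(\cdot,0)$ its \emph{core}. One may always decrease the width. One may replace $g$ by an $r$-slow metric that is within a factor $2$ of it, at the cost of multiplying $\La$ by at most $4$. The definition is invariant under rescaling all lengths.

\begin{Le}\label{separation}
Let $\Phi$ be a $\La$-tube over $(g,r)$, where $g$ is left invariant. If the closed ball of radius $r$ about $x$ lies in $U$, then for all $x'\in U$,
\[
|u(x)-u(x')|\ge\La^{-1}\min\{r,\dist_g(x,x')\}.
\]
\end{Le}

\begin{proof}
Suppose that $|u(x)-u(x')|<r/\La$. The segment from $u(x)$ to $u(x')$ lifts through the local diffeomorphism $\Phi$ to a path from $(x,0)$ of length at most $\La|u(x)-u(x')|$. As $\Phi$ is injective, the path ends at $(x',0)$.
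\end{proof}

Each construction below replaces $\Phi$ by a composition $\Phi\circ\Psi$. We say that it has \emph{size at most $\rho$} in a given metric if $\Psi$ moves points of $N$ by at most $\rho$, and the construction at a point uses only the data within distance $\rho$ of it. The new tube is then defined over $U$ minus a collar of width $\rho$. We keep track of the sizes and otherwise suppress the domain.

We begin with the flat model of a fold. It stretches a line by the factor $F$ inside a cylinder of radius about $F^{1/c}$.

\begin{Le}\label{model}
There are $\epsilon_0>0$ and maps $M_F:\R\times B(\epsilon_0)\to\R\times\R^c$, depending smoothly on $F\ge1$ and written $M_F(t,y)=(t+h_F(t,y),\,w_F(t,y))$, with the following properties.
\begin{enumerate}
\item[(1)] $h_F$ and $w_F$ have period $1$ in $t$. If $F\le3/2$, then $h_F=0$ and $w_F=y$.
\item[(2)] $|h_F|\le C$ and $|w_F|\le CF^{1/c}$. Their derivatives in $(F,t,y)$ of order at most $3$ are bounded by $CF^K$.
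\item[(3)] As a function of $(Ft,y)$, the map $M_F$ has singular values in $[1/C,C]$ and second derivatives at most $C$.
\item[(4)] $|M_F(t,y)-M_F(t',y')|\ge C^{-1}\min\{1,\,F|t-t'|+|y-y'|\}$.
\end{enumerate}
\end{Le}

\begin{proof}
First we construct a zigzag in the plane. Let $\psi\ge0$ be smooth and even, positive exactly on $(-1/4,1/4)$, with integral $1/2$. Define $X_F$ by
\[
X_F(0)=0,\qquad X_F'(t)=\sum_{j\in\Z}F\psi\big(F(t-j/2)\big).
\]
Let $Z_F$ be the convolution of $F\dist(t,\Z)$ with $2F\psi(Ft)$. The curve $(X_F,Z_F)$ consists of vertical segments, run at speed $F$, joined by turns at the times $j/2$. In the parameter $Ft$ all turns are congruent to one fixed regular arc. Also $0\le Z_F\le F/2$ and $X_F(t+1)=X_F(t)+1$. Put
\[
\Gamma_F(t)=(1-\beta(F))\,(t,0)+\beta(F)\,(X_F(t),Z_F(t)),
\]
where $\beta$ is smooth and nondecreasing, vanishes for $F\le3/2$, and equals $1$ for $F\ge2$.

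In the parameter $Ft$, the curve $\Gamma_F$ has speed comparable to $1$ and bounded derivatives of every order. Moreover
\[
|\Gamma_F(t)-\Gamma_F(t')|\ge C^{-1}\min\{1,F|t-t'|\}.
\]
Indeed, between two consecutive times $j/2$ both coordinates are monotone. If some $j/2$ lies between $t$ and $t'$, the first coordinate alone gives the bound. Let $\nu_F$ be the unit normal of $\Gamma_F$, equal to $(0,1)$ for $F\le3/2$. For $|y_1|$ less than a fixed constant, the map $\Gamma_F(t)+y_1\nu_F(t)$ then satisfies the planar versions of (3) and (4). This settles the case $c=1$.

For $c\ge2$ we coil the second coordinate. There is a self-avoiding ray in $\Z^c$ whose $k$th vertex has norm at most $Ck^{1/c}$. To get one, place cubes with $3,9,27,\dots$ vertices on a side one after another along the diagonal, and run through each of them row by row, from a corner to the opposite corner. We let the ray begin with a segment of the first axis that contains $0$ in its interior. Round off its corners in a fixed way, parametrize it by arclength $z$, and choose a parallel normal frame. The normal exponential map is an embedding $W(z,y_2,\dots,y_c)$ of a thin half-cylinder in $\R^c$. It has bounded derivatives of every order, its differential has bounded inverse, and it is the inclusion near $0$. It also satisfies
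\[
|W(\zeta)-W(\zeta')|\ge C^{-1}\min\{1,|\zeta-\zeta'|\},\qquad|W(z,\cdot)|\le C(1+|z|)^{1/c}.
\]
Write $\Gamma_F(t)+y_1\nu_F(t)=(x,z)$ and put $M_F(t,y)=(x,W(z,y_2,\dots,y_c))$. All four properties follow from the formulas.
\end{proof}

The next lemma transplants this model. The function $s$ is the phase of the fold, and $P$ is its period measured in $g$.

\begin{Le}\label{fold}
There are constants $C_1,K_1\ge1$, depending only on $m$, with the following property. Let $\Phi$ be a $\La$-tube over $(g,r)$. Let $F$ be a smooth function with values in $[1,\Theta]$. Let $s$ be a smooth function without critical points on a neighborhood of the support of $F-1$, and put $P=1/|ds|_g$. Suppose that $g$, $F$ and $ds$ are $\ell$-slow. Suppose also that $0<P_-\le\min\{r,\ell/(C_1\Theta^{K_1})\}$ and that, wherever $s$ is defined,
\[
P_-\le P,\qquad C_1PF^{1/c}\le r,\qquad C_1\Theta^{K_1}P\le\ell .
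\]
Then there is a $C_1\La$-tube over $(g',P_-/C_1)$, where
\[
g'=g+(F^2-1)P^2\,ds^2 .
\]
The construction has size at most $r$ in $g$, and $g'$ is $\ell/(C_1\Theta^{K_1})$-slow.
\end{Le}

\begin{proof}
The last assertion follows by differentiating the formula for $g'$, since $g\le g'\le\Theta^2g$.

Let $\xi$ be the vector field that is $g$-orthogonal to $\ker ds$ and has $ds(\xi)=1$. Then $|\xi|_g=P$. For $|y|<P_-/C_1$ define
\[
\Psi(x,y)=\big(x\exp(h\,\xi(x)),\ P(x)\,w\big),
\]
where $h=h_{F(x)}$ and $w=w_{F(x)}$ are evaluated at $(s(x),y/P(x))$. This is the identity where $F\le3/2$, and we extend it by the identity. By Lemma \ref{model}(2), $\Psi$ moves points of $N$ by at most $CP$, and its second component lies in $B(r)$ if $C_1$ is large.

Fix $x_0$ with $F(x_0)\ge5/4$, and let $F_0,P_0,\xi_0,s_0$ be the values of $F,P,\xi,s$ at $x_0$. Because $F$ is slow, $s$ is defined on the ball of radius $\ell/C$ about $x_0$. Write the exponential coordinate at $x_0$ as $v=v^\perp+t\xi_0$, with $v^\perp\in\ker ds$. At $x_0$ we have
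\[
g=|dv^\perp|^2+P_0^2\,dt^2,\qquad g'=|dv^\perp|^2+F_0^2P_0^2\,dt^2 .
\]
Freezing the coefficients of $\Psi$ gives the map
\[
\Psi_0(v,y)=\big(v+h_{F_0}\,\xi_0,\ P_0\,w_{F_0}\big),
\]
with $h_{F_0}$ and $w_{F_0}$ evaluated at $(s_0+t,y/P_0)$. Up to translations, $\Psi_0$ is the product of the identity of $\ker ds$ and the map $M_{F_0}$ magnified by $P_0$. We measure the source by $g'_{x_0}$ and the target by $g_{x_0}$, adding the Euclidean metric of $\R^c$ to both. Then $\Psi_0$ has singular values in $[1/C,C]$ and second derivatives at most $C/P_0$, and
\begin{equation}\label{frozen}
|\Psi_0(\zeta)-\Psi_0(\zeta')|\ge C^{-1}\min\{P_0,|\zeta-\zeta'|\}.
\end{equation}

Now compare $\Psi$ with $\Psi_0$ over the $g$-ball of radius $CP_0$ about $x_0$. Each term of the difference involves either the variation of $F$, $P$, $\xi$ or $ds$, or a Lie bracket. So it contains a factor $P_0/\ell$. By Lemma \ref{model}(2), the other factors contribute at most a power of $\Theta$. Thus
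\begin{equation}\label{compare}
|\nabla^j(\Psi-\Psi_0)|\le\epsilon P_0^{1-j}\quad(j=0,1,2),\qquad\epsilon=C\Theta^KP_0/\ell .
\end{equation}
By taking $C_1$ and $K_1$ large we make $\epsilon$ smaller than any given constant depending on $m$. Hence $\Psi$, as a map from $g'$ to $g$, has singular values in $[1/C,C]$ and second derivatives at most $C/P_-$. The chain rule gives the required bounds for $\Phi\circ\Psi$.

It remains to show that $\Psi$ is injective. Suppose that $\Psi(\zeta)=\Psi(\zeta')$. We may assume that $\zeta$ lies over a point $x_0$ with $F(x_0)\ge3/2$. Since $\Psi$ moves points by at most $CP\ll\ell$ and $P$ varies slowly, $\zeta'$ lies over the $g$-ball of radius $CP_0$ about $x_0$. By \eqref{frozen} and \eqref{compare}, $|\zeta-\zeta'|\le C\epsilon P_0$. On a ball of this radius $\Psi$ is injective, by the inverse function theorem. So $\zeta=\zeta'$.
\end{proof}

Each fold multiplies $\La$ by a constant. The second operation brings $\La$ back to a fixed value and makes the metric left invariant again. Its cost in width is a power of the discrepancy to be repaired.

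\begin{Le}\label{repair}
There are constants $\La_0\ge2$ and $K_2$, depending only on $m$, with the following property. Let $\Phi$ be a $\La$-tube over $(g,r)$, and let $\ga$ be a left invariant metric with
\[
\Theta^{-2}\ga\le g\le(2\La)^{-2}\ga .
\]
Then there is a $\La_0$-tube over $(\ga,r\Theta^{-K_2})$. The construction has size at most $r$ in $g$.
\end{Le}

\begin{proof}
We have $\Theta\ge2\La\ge2$, so constants and powers of $\La$ can be absorbed in powers of $\Theta$. Note that $\ga$ is $r\Theta^{-K}$-slow.

\emph{Step 1. Making the tube almost isometric.} Let $A(x)=D\Phi(x,0)$, a linear isomorphism $\n\oplus\R^c\to\R^m$. We have $|\nabla A|\le\La/r$. Take a cover by $\ga$-balls of radius $r\Theta^{-K}$ and bounded multiplicity. Average the values of $A$ at their centers with a partition of unity. This gives a smooth field $\tilde A$ with
\[
|\tilde A-A|_g\le\frac1{100\La},\qquad|\nabla^j\tilde A|_g\le\Theta^Kr^{-j}\quad(j=1,2).
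\]
Let $\tilde g$ be the pullback of the Euclidean metric by $\tilde A|_\n$. It is $r\Theta^{-K}$-slow, and $\Theta^{-K}\ga\le\tilde g\le\ga$.

The Gram--Schmidt process gives linear maps $(E_1(x),E_2(x)):\R^c\to\n\oplus\R^c$ such that $\tilde A\circ(E_1,E_2)$ is an isometry onto the orthogonal complement of $\tilde A(\n)$. Their derivatives of order $j\le2$ are at most $\Theta^Kr^{-j}$. Put
\[
\tilde\Phi(x,y)=\Phi\big(x\exp(E_1(x)y),\ E_2(x)y\big),\qquad|y|<\tilde r=r\Theta^{-K'},
\]
where $K'$ is large compared with the previous exponents. Then $D\tilde\Phi$ is within $1/10$ of an isometry for $\tilde g$, and $|\nabla^2\tilde\Phi|\le\Theta^K/r$. Since $\Phi$ is injective, two points with the same image under $\tilde\Phi$ are within distance $\Theta^K\tilde r$ of each other. By the inverse function theorem they coincide. So $\tilde\Phi$ is a $2$-tube over $(\tilde g,\tilde r)$.

\emph{Step 2. Adding $\ga$ to the metric.} Cover $N$ by $\ga$-balls $B_a$ of radius $r\Theta^{-K}$, in such a way that the balls $3B_a$ fall into at most $C$ families of disjoint balls. Let $\beta_a$ be a standard cutoff function that equals $1$ on $B_a$ and is supported in $2B_a$. Let $v_{a,1},\dots,v_{a,n}$ be $\ga$-orthonormal exponential coordinates on $3B_a$.

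For each family and each $i\le n$ in turn, apply Lemma \ref{fold} to the current tube and the current metric $\hat g$, taking on the balls of the family
\[
s=v_{a,i}/P_0,\qquad F=\big(1+\beta_a^2\,|dv_{a,i}|_{\hat g}^2\big)^{1/2}.
\]
This adds $\sum\beta_a^2\,dv_{a,i}^2$ to $\hat g$, the sum being over the family. All the metrics that occur lie between $\Theta^{-K}\ga$ and $C\ga$. Hence $F\le\Theta^K$ and $\Theta^{-K}\le P/P_0\le C$. All the data are $r\Theta^{-K}$-slow. So the hypotheses of Lemma \ref{fold} hold when the constant $P_0$ is the current width times $\Theta^{-K}$, with $K$ large enough. Each fold divides the width by at most a power of $\Theta$.

There are at most $C$ folds. The result is therefore a $C$-tube of width at least $r\Theta^{-K}$ over the metric
\[
\tilde g+\sum_{a,i}\beta_a^2\,dv_{a,i}^2 ,
\]
which lies between $\ga/C$ and $C\ga$. After decreasing the width, it is a $\La_0$-tube over $\ga$ for a constant $\La_0$ depending only on $m$. The total size in $g$ is at most $r$ if the radii and $\tilde r$ were chosen small enough.
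\end{proof}

\section{Proof of the main theorems}\label{pro}

We keep the notation of Section \ref{folds}. The following proposition passes from one scale to the next, and it is the main step of the proof.

\begin{Prop}\label{step}
Let $a,b>0$. If $T$ is large enough in terms of $m,a,b$, and $\eta$ is small enough in terms of $m,a,b,T$, then the following holds. Let $\theta_1,\dots,\theta_n$ be a left invariant coframe, and put $\ga=\sum\theta_i^2$ and $\ga^+=\sum\sigma_i^2\theta_i^2$. Suppose that $\ga$ is $\eta^{-1}$-slow and that the constants $\sigma_i$ satisfy
\begin{equation}\label{sigma}
e^{aT}\le\sigma_i\le e^{bT},\qquad\sigma_1\cdots\sigma_n\le e^{(1-a)cT}.
\end{equation}
Then for every $\La_0$-tube over $(\ga,1)$ with core $u$, there is a $\La_0$-tube over $(\ga^+,e^{-T})$ with core $u^+$, such that $|u^+-u|\le1/(10\La_0)$. The construction has size at most $1/10$ in $\ga$.
\end{Prop}

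\begin{proof}
Let $\mu=10^n$. Fix an integer $k>\mu$ with
\begin{equation}\label{choosek}
K_2\,b\mu/k\le a/2 ,
\end{equation}
and put
\[
\La=(4C_1)^{nk}\La_0,\qquad F_i=(\sigma_i/2\La)^{1/k}.
\]
For large $T$ we have $F_i\ge1$. After fixing $T$ we shall choose two large numbers $\ell$ and $E$, and finally $\eta$. We write $C_T$ for constants that depend only on $m,a,b,T$.

First decrease the width of the tube to $\epsilon=1/(100\La_0^2)$. We then treat the directions $i=1,\dots,n$ one after another, using $k$ folds for each. After every fold the metric will have the form $g=\sum\varrho_l^2\theta_l^2$, with functions $1\le\varrho_l\le F_l^k$. Initially all $\varrho_l=1$, and the folds for the direction $i$ will change only $\varrho_i$.

\emph{The cutoff functions for the direction $i$.} Consider the auxiliary left invariant metric
\[
\ga_*=\theta_i^2+E^{-2}\sum_{l\ne i}\theta_l^2 .
\]
Its balls are much shorter in the direction $i$ than in the others. For $\eta$ small, its balls of radius $10\ell$ are almost Euclidean in exponential coordinates. Let $\mathcal Z$ be a maximal $\ell$-separated set for $\ga_*$, and put $v_z(x)=\log(z^{-1}x)$ for $z\in\mathcal Z$. Every $x$ satisfies $|v_z(x)|_*<2\ell$ for some $z$. By volume comparison, it satisfies $|v_z(x)|_*\le3\ell$ for at most $\mu$ points $z$.

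Choose disjoint closed intervals $I_1,\dots,I_k\subset(2,3)$ with midpoints $t_1,\dots,t_k$. Choose smooth functions $\beta_j:\R\to[0,1]$ that vanish near $t_j$ and equal $1$ outside $I_j$. Define
\[
\chi_j(x)=\prod_{z\in\mathcal Z}\beta_j\big(|v_z(x)|_*/\ell\big),\qquad
\Omega_j=\{x:\ |v_z(x)|_*\ne t_j\ell\ \text{ for all }z\}.
\]
These have three properties.
\begin{enumerate}
\item[(a)] At each point, $\chi_j=1$ for all but at most $\mu$ values of $j$. This is because each $z$ with $|v_z(x)|_*\le3\ell$ affects at most one $j$.
\item[(b)] The support of $\chi_j$ lies in the open set $\Omega_j$. Each component of $\Omega_j$ lies in some set $\{|v_z|_*<3\ell\}$, since it meets some $\{|v_z|_*<2\ell\}$ and cannot cross the sphere $\{|v_z|_*=t_j\ell\}$.
\item[(c)] $|\nabla^p\chi_j|_{\ga_*}\le C_T\,\ell^{-p}$ for $p\le3$.
\end{enumerate}

\emph{The $j$th fold for the direction $i$.} Suppose that we have a tube of width $r$ over a metric $g=\sum\varrho_l^2\theta_l^2$ with
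\[
\varrho_i=F_i^{\chi_1+\dots+\chi_{j-1}} .
\]
Put $F=F_i^{\chi_j}$ and $P_0=r/(2C_1F_i^{1/c})$. For each component of $\Omega_j$ choose $z$ as in (b). Write $v_z=(v_i,v^\perp)$ in the basis dual to the $\theta_l$, and define on this component
\[
s=\frac1{P_0}\int_0^{v_i}\varrho_i(\tau,v^\perp)\,d\tau .
\]
The interval of integration has length at most $3\ell$. By (c), the derivatives of $\varrho_i$ with respect to $v^\perp$ are at most $C_T/(E\ell)$. Hence, in the norm of $\ga$,
\[
P_0\,ds=\varrho_i\,\theta_i+O(C_T/E)+o(1),
\]
where $o(1)$ tends to zero with $\eta$ for fixed $\ell$ and $E$. In the same way, $g$, $F$ and $ds$ are $(\ell/C_T)$-slow when $\eta$ is small.

Now choose $\ell$ and $E$ large and then $\eta$ small. The period $P=1/|ds|_g$ lies in $[P_0/2,2P_0]$, and Lemma \ref{fold} applies with $\Theta=F_i$ and $P_-=P_0/2$. The metric $g'$ that it produces is within a factor $2$ of the diagonal metric in which $\varrho_i$ is replaced by $\varrho_iF$. We pass to this diagonal metric. In all, the constant of the tube has been multiplied by at most $4C_1$, and its width has been divided by $4C_1^2F_i^{1/c}$.

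\emph{The repair.} After all $nk$ folds we have a $\La$-tube over $(g,r)$. By \eqref{sigma},
\[
r=\epsilon\,(4C_1^2)^{-nk}\prod_iF_i^{-k/c}\ \ge\ \epsilon\,(4C_1^2)^{-nk}\,e^{-(1-a)T}.
\]
By (a), $F_i^{k-\mu}\le\varrho_i\le F_i^k$ everywhere. Therefore
\[
\Theta^{-2}\ga^+\le g\le(2\La)^{-2}\ga^+,\qquad\text{where}\quad\Theta=2\La\,e^{b\mu T/k}.
\]
Lemma \ref{repair} gives a $\La_0$-tube over $\ga^+$ of width $r\Theta^{-K_2}$. By \eqref{choosek} this width is at least
\[
\epsilon\,(4C_1^2)^{-nk}(2\La)^{-K_2}\,e^{-(1-a/2)T}.
\]
The factor in front of the exponential does not depend on $T$. So for large $T$ the width exceeds $e^{-T}$, and we decrease it to $e^{-T}$.

Each operation has size at most the current width, in a metric that dominates $\ga$, and the widths at least halve at each fold. So the total size in $\ga$ is at most $2\epsilon$. If $\Phi$ is the original tube, then $u^+(x)=\Phi(x',y')$ with $\dist_\ga(x,x')\le2\epsilon$ and $|y'|<\epsilon$. Hence $|u^+-u|\le3\epsilon\La_0\le1/(10\La_0)$.
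\end{proof}

We now iterate. We may assume that $T\ge1$ and that $\eta$ is as small as we like.

\begin{Prop}\label{iterate}
Let $a,b,T,\eta$ be as in Proposition \ref{step}. Let $\ga_0,\ga_1,\dots$ be a finite or infinite sequence of left invariant $\eta^{-1}$-slow metrics. Suppose that for each $j$ the pair $(\ga_j,e^{-2T}\ga_{j+1})$, when simultaneously diagonalized, satisfies \eqref{sigma}. Then there is a map $u$ from the unit ball of $\ga_0$ about $e$ to $\R^m$ such that, for all $j$ and all $x,y$ in this ball,
\begin{align*}
\dist_{\ga_j}(x,y)\le1\quad&\Longrightarrow\quad|u(x)-u(y)|\le2\La_0\,e^{-jT},\\
\dist_{\ga_j}(x,y)\ge1\quad&\Longrightarrow\quad|u(x)-u(y)|\ge(2\La_0)^{-1}e^{-jT}.
\end{align*}
\end{Prop}

\begin{proof}
Identify $(\n,\ga_0)$ isometrically with $\R^n$. For small $\eta$, the map $(x,y)\mapsto(\log x,y)$ is a $2$-tube over $(\ga_0,1)$ on the ball of radius $5$. Apply Proposition \ref{step} repeatedly, rescaling each time. We obtain $\La_0$-tubes over $(e^{-2jT}\ga_j,\,e^{-jT})$ whose cores satisfy
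\[
|u_{j+1}-u_j|\le e^{-jT}/(10\La_0).
\]
Since $\ga_j\ge e^{2jT}\ga_0$, the collars removed have total $\ga_0$-width at most $1/5$. So all the tubes are defined over the $\ga_0$-ball of radius $4$.

Let $u$ be the last core, or the limit of the cores if the sequence is infinite. Then $|u-u_j|\le e^{-jT}/(5\La_0)$. The first implication follows from the upper bound on the differential of the $j$th tube. The second follows from Lemma \ref{separation}.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main2}.}
Suppose that $m>Q$. Since $\la_1>1$, we have $n<Q<m$. Choose $a>0$ with $a<\la_1-1$ and $Q-n\le(1-a)c$, and let $b=\la_n$. Let $\ga$ be a left invariant metric on $N$. The singular values of $e^{-T}e^{TD}$ with respect to $\ga$ have product $e^{(Q-n)T}$, and for large $T$ they lie in $[e^{aT},e^{bT}]$. Fix such a $T$, large enough for Proposition \ref{step}, and then fix $\eta$.

Multiply $\ga$ by a large constant so that it becomes $\eta^{-1}$-slow. This does not change the singular values, and it changes $d_D$ by a bounded factor. The metrics $\ga_j=\delta_{jT}^*\ga$ then satisfy the hypotheses of Proposition \ref{iterate}. Let $u$ be the resulting map.

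Let $x\ne y$ lie in the $\ga$-ball of radius $1/2$ about $e$, and let $j\ge1$ be the first index with $\dist_{\ga_j}(x,y)>1$. Then $d_D(x,y)$ is comparable to $e^{-jT}$. By Proposition \ref{iterate}, applied with the indices $j-1$ and $j$, so is $|u(x)-u(y)|$. The constants do not depend on $x$ and $y$. Thus $u$ is biLipschitz for $d_D$ on a neighborhood of $e$. The maps
\[
x\longmapsto e^t\big(u(\delta_{-t}x)-u(e)\big)
\]
are biLipschitz with the same constant, on sets that exhaust $N$ as $t\to\infty$. By the Arzel\`a--Ascoli theorem, a subsequence converges to a biLipschitz embedding of $(N,d_D)$ in $\R^m$.

Conversely, suppose that such an embedding exists. The image of a closed ball has Hausdorff dimension $Q$, so $m\ge Q>n$. By Proposition \ref{obstruction} this image is porous. Hence $Q<m$.
\qed

\medskip
\noindent{\bf Proof of Theorem \ref{main1}.}
Suppose that $m>q$, and choose $\alpha$ with $Q/m<\alpha<\la_1$. The derivation $D/\alpha$ has trace less than $m$, and its eigenvalues have real parts greater than $1$. By Theorem \ref{main2} there is a biLipschitz embedding $f:(N,d_D^{\,\alpha})\to\R^m$. Define a map from $S$ to the upper half space model of $\h^{m+1}$ by
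\[
(x,t)\longmapsto(f(x),e^{\alpha t}).
\]
Formula \eqref{distance}, applied to $S$ and to $\h^{m+1}$, shows that this map multiplies distances by $\alpha$ up to a bounded additive error. In particular it is a quasiisometric embedding.

Conversely, suppose that $S$ embeds quasiisometrically in $\h^{m+1}$. The boundary map embeds an $n$-sphere in an $m$-sphere, so $m\ge n$. If $m=n$, the boundary map is onto. Then every geodesic of $\h^{n+1}$ lies within a bounded distance of the image, so the embedding is a quasiisometry, contrary to our assumption. Hence $m>n$, and Proposition \ref{obstruction} gives $m>q$.
\qed

\section{Proof of the corollaries}\label{proof-co}

\noindent{\bf Proofs of Corollaries \ref{c1}, \ref{c2} and \ref{c3}.}
By \cite[Corollary 1.3]{X}, $G_A$ is quasiisometric to $\h^{n+1}$ exactly when the real part Jordan form of $A$ is scalar. In that case $\tr A/\la_1=n$, and $G_A$ embeds in $\h^{m+1}$ exactly when $m\ge n$. In all other cases Theorem \ref{main1} applies. This proves Corollary \ref{c1}.

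For the three symmetric spaces in Corollary \ref{c2}, the pair $(n,q)$ is $(2k-1,2k)$, $(4k-1,4k+2)$ and $(15,22)$ respectively. Since $q>n$, Proposition \ref{obstruction} shows that none of them is quasiisometric to $\h^{n+1}$. By Theorem \ref{main1}, the smallest target is $\h^{q+2}$.

For Corollary \ref{c3}, let $D$ be the grading derivation of $G$ divided by $\alpha$. Then $d_D$ is comparable to $d^\alpha$, its smallest eigenvalue is $1/\alpha>1$, and its trace is $Q/\alpha$. Now apply Theorem \ref{main2}.
\qed

\medskip
\noindent{\bf Proof of Corollary \ref{c4}.}
By the theorems of Gromov \cite{Gr} and Malcev, $\Gamma$ is quasiisometric to a simply connected nilpotent Lie group $N$ with a left invariant Riemannian distance $d_N$. Write $\n=\bigoplus V_i$, where $V_i$ is a complement to the $(i+1)$st term of the lower central series in the $i$th term, and choose an inner product $\langle\,,\rangle_i$ on each $V_i$. By Guivarc'h \cite{Gu}, $Q=\sum i\dim V_i$, and outside a compact set $d_N(e,\exp v)$ is comparable to $\max_i|v_i|^{1/i}$.

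Suppose that $m>Q/\alpha$. For $R\ge1$ and a constant $L$, consider the left invariant metric
\[
\ga^R=L^2\sum_iR^{-2i}\langle\,,\rangle_i .
\]
Since $[V_i,V_j]\subset\bigoplus_{l\ge i+j}V_l$, all these metrics are $\eta^{-1}$-slow once $L$ is large in terms of $\eta$ and $N$. For large $R$, the unit ball of $\ga^R$ lies between two $d_N$-balls whose radii are comparable to $R$.

Given an integer $J$, put $\ga_j=\ga^{R_j}$, where $R_j=e^{(J-j)T/\alpha}$ for $0\le j\le J$. For the pair $(\ga_j,e^{-2T}\ga_{j+1})$, the numbers in \eqref{sigma} are $e^{(i/\alpha-1)T}$, with multiplicities $\dim V_i$. Their product is $e^{(Q/\alpha-n)T}$. So \eqref{sigma} holds for suitable $a,b>0$ that do not depend on $T$. Fix $T$, then $\eta$, then $L$, and let $u$ be the map given by Proposition \ref{iterate}. Then $f=e^{JT}(u-u(e))$ satisfies
\begin{equation}\label{rough}
C^{-1}d_N(x,y)^\alpha-C\le|f(x)-f(y)|\le C\,d_N(x,y)^\alpha+C
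\end{equation}
with $C$ independent of $J$, on balls that exhaust $N$ as $J\to\infty$. Compose with a quasiisometry $\Gamma\to N$ and take a pointwise limit. We get a map $f:\Gamma\to\R^m$ that satisfies \eqref{rough} for the word metric $d$, with another constant.

Choose $R$ so that the left side of \eqref{rough} is at least $d^\alpha/(2C)+2$ when $d\ge R$. The balls of radius $R$ in $\Gamma$ have bounded cardinality. So we can enumerate $\Gamma$ and move the values of $f$ one at a time, each by at most $1$, in such a way that distinct points at distance less than $R$ have images a fixed positive distance apart. The resulting map is a biLipschitz embedding of $(\Gamma,d^\alpha)$.

Conversely, a biLipschitz embedding of $(\Gamma,d^\alpha)$ in $\R^m$ induces one of the $\alpha$-snowflake of the asymptotic cone of $\Gamma$. By Pansu's theorem \cite{P1}, this cone is a Carnot group of Hausdorff dimension $Q$. Corollary \ref{c3} now gives $m>Q/\alpha$.
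\qed

\end{document}
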